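# Scalar curvature and convergence in measure: a short proof via the harmonic oscillator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazurowski and Yao proved that, on a closed 3-manifold, nonnegative scalar curvature is preserved when uniformly bi-Lipschitz smooth metrics converge in measure to a smooth metric. We give a short proof using only linear analysis. It is local, and it works in every dimension and for every lower bound. A small modification replaces the bi-Lipschitz hypothesis by $L^p$ bounds on the metrics and their inverses.

## 1. Introduction

### Previous results

Gromov [G1] proved that lower bounds on the scalar curvature $R$ pass to smooth $C^0$ limits of smooth metrics. Bamler [B] gave a Ricci flow proof, and Lott [Lo] simplified Gromov's argument. Gromov [G2, §3.1.3] asked whether convergence in measure suffices, especially under a uniform bi-Lipschitz bound.

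For bi-Lipschitz constants close to $1$, this was proved by Mazurowski and Yao [MY1] in dimension three and by Lee [Le] in all dimensions $n\ge3$. Mazurowski and Yao [MY2, Theorem 4] then allowed an arbitrary bi-Lipschitz constant, for $R\ge0$ on closed 3-manifolds. They also showed that convergence in measure alone is not enough [MY2, Theorem 3]. To my knowledge, theirs is the only previous proof for arbitrary bi-Lipschitz constant, and the case $n\ge4$ was open.

### What is new

Throughout, $M$ is a manifold without boundary of dimension $n\ge2$, not necessarily compact or spin, and $\kappa\in\mathbb R$.

**Theorem 1.** *Let $g_k$ and $g$ be smooth metrics on $M$ such that $g_k\to g$ locally in measure and $K^{-2}g\le g_k\le K^2g$ for some constant $K$. If $R_{g_k}\ge\kappa$ for all $k$, then $R_g\ge\kappa$.*

The main theorem of [MY2] is the case where $M$ is closed, $n=3$ and $\kappa=0$. The proof there uses $p$-harmonic functions and their regularizations, a level set monotonicity formula, an asymptotic expansion of a nonlinear boundary value problem, and Gehring's lemma.

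The proof below uses none of these. Besides basic Sobolev space theory, it needs four textbook facts, each stated where it is used:

- the Lichnerowicz formula;
- the homotopy invariance of the index of an operator;
- the spectrum of the harmonic oscillator;
- the form of a metric in normal coordinates.

The same argument gives the following extension.

**Theorem 2.** *Theorem 1 remains true if the bi-Lipschitz bound is replaced by the assumption that $g_k$ and $g_k^{-1}$ are bounded in $L^p_{\rm loc}(M,g)$ for some $p>n^2/2$.*

This removes the entropy hypothesis from [MY2, Theorem 6] and answers [MY2, Question 9] for $p>n^2/2$. No claim is made for smaller $p$.

### The idea

On $\mathbb R^n$, write $r=|x|$ and identify a metric $h$ with its matrix. For a positive, locally Lipschitz function $\lambda$, put
$$
V(h,\lambda)=\lambda^2r^2-r\,|d\lambda|_h-\lambda\operatorname{tr}\big(h^{-1/2}\big).
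$$
If $h=I$ and $\lambda$ is constant, then $-\Delta+V$ is a harmonic oscillator with lowest eigenvalue $0$.

Lemma 3 says that $-\Delta_h+\frac14R_h+V$ is never a positive operator. Lemma 4 says that on a small ball it becomes positive if the scalar curvature is replaced by a larger constant. After this replacement the quadratic form contains no derivatives of the metric, so we can pass to the limit in it.

The tools have well-known sources. Dirac operators with potentials go back to Callias [C], and the flat model below is Witten's [W]. The use of a large potential to outweigh uncontrolled curvature is familiar from the work of Cecchini and Zeidler [CZ]. Passing from spinors to a scalar spectral inequality by Kato's inequality is also standard; see for example [CPW]. Lemma 4 uses the classical vector field proof of Hardy-type inequalities.

## 2. An inequality for every metric

**Lemma 3.** *Let $h$ be a smooth metric and $\lambda$ a positive Lipschitz function on $\mathbb R^n$. Suppose that, outside a compact set, $h=I$ and $\lambda$ equals a constant $T$. Then there is a nonzero $\varphi\in H^1(\mathbb R^n)$ with $r\varphi\in L^2$ and*
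$$
\int_{\mathbb R^n}\Big[\,|d\varphi|_h^2+\big(\tfrac14R_h+V(h,\lambda)\big)\varphi^2\Big]dv_h\le0. \tag{1}
$$

*Proof.* **The operator.** On the exterior algebra $E=\Lambda^*\mathbb R^n$, with its standard inner product, define
$$
c(v)=v\wedge{}-\iota_v,\qquad b(v)=v\wedge{}+\iota_v\qquad(v\in\mathbb R^n).
$$
Both exchange even and odd forms. Moreover $c(v)$ is skew, $b(v)$ is symmetric, and
$$
-c(v)^2=b(v)^2=|v|^2,\qquad c(v)b(w)=-b(w)c(v).
$$
Write $c_i,b_i$ for their values on the standard basis.

The vector fields $e_i=\sum_j(h^{-1/2})_{ij}\partial_j$ form an $h$-orthonormal frame. For $s:\mathbb R^n\to E$ set
$$
\nabla_Xs=Xs+\tfrac14\sum_{i,j}h(\nabla^h_Xe_i,e_j)\,c_ic_js,\qquad Ds=\sum_ic_i\nabla_{e_i}s.
$$
These are the spin connection and the Dirac operator of $h$ for the Clifford module $(E,c)$. Thus $\nabla$ is metric, $D$ is formally self-adjoint in $L^2(dv_h)$, and the Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14R_h$ holds [LM, Ch. II, §§4, 5, 8]. Define
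$$
P=D+\lambda\,b(x).
$$

**The estimate.** Each $b_j$ commutes with $\nabla$ and anticommutes with each $c_i$. Hence the cross term in $P^2$ has order zero:
$$
D\circ\lambda b(x)+\lambda b(x)\circ D=\sum_i(e_i\lambda)\,c_i\,b(x)+\lambda\sum_{i,j}(h^{-1/2})_{ij}\,c_ib_j.
$$
The first term on the right has norm $r|d\lambda|_h$. The second equals $\lambda\sum_i\mu_i\,c(v_i)b(v_i)$, where the $v_i$ are orthonormal eigenvectors of $h^{-1/2}$ with eigenvalues $\mu_i>0$. Its norm is therefore at most $\lambda\operatorname{tr}(h^{-1/2})$. Expanding $|Ps|^2$ and integrating by parts gives
$$
\int|Ps|^2\,dv_h\ \ge\ \int\Big[\,|\nabla s|_h^2+\big(\tfrac14R_h+V(h,\lambda)\big)|s|^2\Big]dv_h. \tag{2}
$$
This holds for $s\in C_c^\infty$, and by density for all $s$ in the Hilbert space
$$
\mathcal H=\{s\in H^1(\mathbb R^n;E):\ rs\in L^2\}.
$$
It now suffices to find a nonzero $s\in\mathcal H$ with $Ps=0$. Indeed, $\varphi=|s|$ then satisfies (1), by (2) and Kato's inequality $\big|d|s|\big|_h\le|\nabla s|_h$.

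**A zero mode.** Outside a compact set, $\nabla$ is the ordinary derivative and $\frac14R_h+V=T^2r^2-nT$. So (2) implies
$$
\|s\|_{\mathcal H}\le C\big(\|Ps\|_{L^2}+\|s\|_{L^2}\big).
$$
The inclusion $\mathcal H\subset L^2$ is compact. Therefore $P:\mathcal H^{\rm even}\to(L^2)^{\rm odd}$ has closed range and finite-dimensional kernel.

The same is true of the operators $P_t$, $0\le t\le1$, built from the metric $(1-t)I+th$ and the function $(1-t)T+t\lambda$. They form a norm-continuous path. Along such a path the index $\dim\ker-\dim\operatorname{coker}\in\mathbb Z\cup\{-\infty\}$ is constant [K, Theorem IV.5.17].

On $j$-forms we have $\sum_ic_ib_i=2j-n$, and so
$$
P_0^2=(-\Delta+T^2r^2-nT)+2jT.
$$
The Hermite functions form an orthonormal basis of $L^2$ consisting of Schwartz eigenfunctions of the operator in parentheses, with nonnegative eigenvalues. Hence $(L^2)^{\rm odd}$ has an orthonormal basis of Schwartz forms $w$ with $P_0^2w=\mu w$ and $\mu\ge2T$. Each $w=P_0(P_0w/\mu)$ lies in the range of $P_0$. Since the range is closed, $P_0$ is onto.

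The $0$-form $e^{-Tr^2/2}$ lies in the kernel of $P_0$. So the index is positive, and $P=P_1$ has a nonzero kernel. ∎

## 3. The opposite inequality on a small ball

**Lemma 4.** *Let $g$ be a smooth metric written in normal coordinates at $0$, and suppose $R_g(0)<\kappa$. Fix $m\ge2$. For sufficiently small $a\in(0,1)$, put $B=\{r<a\}$ and $\lambda=(a^2-r^2)^{-m}$. Then*
$$
\int_B\Big[\,|d\varphi|_g^2+\big(\tfrac\kappa4+V(g,\lambda)\big)\varphi^2\Big]dv_g>0 \tag{3}
$$
*for every nonzero $\varphi\in H^1(B)$ with $\lambda\varphi\in L^2(B)$.*

*Proof.* Let $S$ be the matrix of the Ricci tensor at $0$. Regard $x$ as the radial vector field, and let $\operatorname{div}$ denote the $g$-divergence.

In normal coordinates $g=I+Q(x)+O(r^3)$, where $Q$ is quadratic in $x$ and $\operatorname{tr}Q=-\frac13\,x\cdot Sx$. Consequently
$$
\operatorname{div}x=n+r\partial_r\log\sqrt{\det g}=n-\tfrac13\,x\cdot Sx+O(r^3),
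$$
$$
\operatorname{tr}(g^{-1/2})=n+\tfrac16\,x\cdot Sx+O(r^3).
$$
Choose $\varepsilon>0$ with $R_g(0)+4n\varepsilon<\kappa$, and set
$$
Y=-\tfrac14Sx-\varepsilon x,\qquad X=\lambda x+Y.
$$
By the Gauss lemma, $|x|_g=r$ and $g(x,Y)=x\cdot Y$. Since $\lambda$ is an increasing function of $r$, the Gauss lemma also gives $d\lambda(x)=r|d\lambda|_g$. The terms containing $\lambda^2$ or $d\lambda$ therefore cancel in the function
$$
W:=\tfrac\kappa4+V(g,\lambda)+\operatorname{div}X-|X|_g^2,
$$
leaving
$$
W=\lambda\Big[\operatorname{div}x-\operatorname{tr}(g^{-1/2})-2\,x\cdot Y\Big]+\Big[\tfrac\kappa4+\operatorname{div}Y-|Y|_g^2\Big].
$$
Neither bracket depends on $a$. The first equals $2\varepsilon r^2+O(r^3)$. The second has the value $\frac14(\kappa-R_g(0))-n\varepsilon>0$ at the origin. So $W>0$ on $B$ when $a$ is small.

The integrand in (3) equals
$$
|\nabla\varphi+\varphi X|_g^2+W\varphi^2-\operatorname{div}(\varphi^2X).
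$$
It remains to check that the divergence integrates to zero. The functions $|X|_g^2$, $|\operatorname{div}X|$, $|V|$ and $|X|_g/(a-r)$ are all at most $C\lambda^2$. Thus every term above is integrable, and so is $\varphi^2|X|_g/(a-r)$.

Take cutoffs $\chi_j\in C_c^\infty(B;[0,1])$ with $\chi_j=1$ on $\{r\le a-1/j\}$ and $|d\chi_j|_g\le C/(a-r)$. By dominated convergence,
$$
\int_B\operatorname{div}(\varphi^2X)\,dv_g=-\lim_{j\to\infty}\int_B\varphi^2\,d\chi_j(X)\,dv_g=0.\qquad∎
$$

## 4. Proof of Theorem 1

Suppose $R_g<\kappa$ at some point. Take $g$-normal coordinates there, and let $B$ and $\lambda$ be given by Lemma 4 with $m=2$, with $\overline B$ inside the chart. After passing to a subsequence, $g_k\to g$ almost everywhere on $B$. Constants $C$ below do not depend on $k$.

**Step 1: localization.** Extend $g_k|_{\overline B}$ in any way to a smooth metric $h_k$ on $\mathbb R^n$ that is Euclidean outside a compact set. Choose a constant $T_k\ge k$ so large that
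$$
\tfrac14R_{h_k}+T_k^2r^2-T_k\operatorname{tr}(h_k^{-1/2})>0\quad\text{on }\{r\ge a\}.
$$
Let $\lambda_k=\min(\lambda,T_k)$ on $B$ and $\lambda_k=T_k$ elsewhere. This function is Lipschitz, so Lemma 3 applies to $(h_k,\lambda_k)$ and gives a function $\varphi_k$.

The potential in (1) is positive outside $B$. Hence $\varphi_k$ cannot vanish identically on $B$, and we may discard the integral over the exterior. Using $R_{g_k}\ge\kappa$, we obtain
$$
\int_B\Big[\,|d\varphi_k|_{g_k}^2+U_k\varphi_k^2\Big]dv_{g_k}\le0,\qquad U_k:=\tfrac\kappa4+V(g_k,\lambda_k). \tag{4}
$$
On each compact subset of $B$ we have $\lambda_k=\lambda$ for large $k$. So $U_k\to U:=\frac\kappa4+V(g,\lambda)$ almost everywhere.

**Step 2: compactness.** We have $|d\lambda_k|\le4a\lambda_k^{3/2}$. Also $\lambda_k^2r^2\ge\frac14a^2\lambda_k^2-C$, because $\lambda$ is bounded on $\{r\le a/2\}$. The bi-Lipschitz bound and Young's inequality now give
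$$
U_k\ge C^{-1}\lambda_k^2-C\quad\text{on }B. \tag{5}
$$
Normalize $\int_B\varphi_k^2\,dx=1$. By (4) and (5),
$$
\int_B\big(|d\varphi_k|^2+\lambda_k^2\varphi_k^2\big)\,dx\le C.
$$
By Rellich's theorem, a subsequence converges to some $\varphi$ weakly in $H^1(B)$, strongly in $L^2(B)$, and almost everywhere. In particular $\varphi\ne0$. By Fatou's lemma, $\lambda\varphi\in L^2(B)$.

**Step 3: the limit.** We have $\int_B\varphi_k^2\,dv_{g_k}\to\int_B\varphi^2\,dv_g$. Applying Fatou's lemma to $(U_k+C)\varphi_k^2\sqrt{\det g_k}\ge0$ therefore gives
$$
\int_BU\varphi^2\,dv_g\le\liminf_k\int_BU_k\varphi_k^2\,dv_{g_k}. \tag{6}
$$
The matrices $A_k=(\det g_k)^{1/4}g_k^{-1/2}$ are uniformly bounded and converge almost everywhere to $A=(\det g)^{1/4}g^{-1/2}$. Hence $A_k\,d\varphi_k\rightharpoonup A\,d\varphi$ weakly in $L^2(dx)$. Since $|A_k\,d\varphi_k|^2dx=|d\varphi_k|_{g_k}^2dv_{g_k}$, weak lower semicontinuity of the norm gives
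$$
\int_B|d\varphi|_g^2\,dv_g\le\liminf_k\int_B|d\varphi_k|_{g_k}^2\,dv_{g_k}. \tag{7}
$$
By (4), (6) and (7),
$$
\int_B\big[\,|d\varphi|_g^2+U\varphi^2\big]dv_g\le0.
$$
This contradicts Lemma 4. ∎

## 5. Proof of Theorem 2

We indicate the changes to Section 4. We may assume $p<\infty$. Since $p>n^2/2$, we can fix $m\ge2$ so large that $\delta=2/(m-1)$ satisfies
$$
\frac{2n+\delta}{2p}<\frac2n. \tag{8}
$$
Use Lemma 4 with this $m$. Step 1 did not use the bi-Lipschitz bound, so (4) still holds. It suffices to find a nonzero $\varphi\in H^1(B)$ with $\lambda\varphi\in L^2$ that satisfies (6) and (7).

Let $K_k(x)\ge1$ be the least number with $K_k^{-2}I\le g_k(x)\le K_k^2I$. The functions $K_k$ are bounded in $L^{2p}(B)$ and converge almost everywhere. Since $|d\lambda_k|\le C\lambda_k^{1+1/m}$, Young's inequality replaces (5) by
$$
U_k\ge C^{-1}\lambda_k^2-C\big(1+\|g_k^{-1/2}\|^{2+\delta}\big),
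$$
where $\|\cdot\|$ is the operator norm. Diagonalizing $g_k$ shows that
$$
\big(1+\|g_k^{-1/2}\|^{2+\delta}\big)\sqrt{\det g_k}\le2K_k^{n+\delta},\qquad\|A_k^{-1}\|\le K_k^{n/2}.
$$
Put $f_k=K_k^{n+\delta}\varphi_k^2$ and normalize $\int_Bf_k\,dx=1$. Then (4) gives
$$
\int_B|A_k\,d\varphi_k|^2\,dx+\int_B\lambda_k^2\varphi_k^2\,dv_{g_k}\le C. \tag{9}
$$

The matrices $A_k^{-1}$ are bounded in $L^{4p/n}$, and $\|\varphi_k\|_{L^2(B)}\le1$. By Hölder's inequality, $\varphi_k$ is bounded in $W^{1,q}(B)$, where
$$
\frac1q=\frac12+\frac n{4p},\qquad 1<q<2\le n.
$$
Pass to a subsequence converging to some $\varphi$ weakly in $W^{1,q}$ and almost everywhere. By the Sobolev and Hölder inequalities, $f_k$ is bounded in $L^t$, where
$$
\frac1t=\frac{n+\delta}{2p}+2\Big(\frac1q-\frac1n\Big)<1
$$
by (8). Since $f_k$ also converges almost everywhere, it converges in $L^1$ by Vitali's theorem. In particular $\varphi\ne0$.

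Fatou's lemma applied to $U_k\varphi_k^2\sqrt{\det g_k}+Cf_k\ge0$ now gives (6). Applied to (9), it gives $\lambda\varphi\in L^2$.

Finally, by (9) we may assume that $A_k\,d\varphi_k\rightharpoonup\xi$ in $L^2$. Since $4p/n>2$, Vitali's theorem gives $A_k^{-1}\to A^{-1}$ in $L^2$. Passing to the limit in $d\varphi_k=A_k^{-1}(A_k\,d\varphi_k)$ yields $d\varphi=A^{-1}\xi$. Thus $\varphi\in H^1(B)$ and (7) holds. As before, this contradicts Lemma 4. ∎
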